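\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\corank}{\operatorname{corank}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Syzygies of torsion bundles on a paracanonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A level $\ell$ curve is a non-singular curve together with a line bundle of order $\ell$. We prove the Torsion Bundle Conjecture of Chiodo, Eisenbud, Farkas and Schreyer, which predicts the graded Betti numbers of the powers of this line bundle on a general paracanonical curve of even genus $g$. The main case is that of the self-dual modules with $g\equiv 2 \bmod 4$, which are governed by an alternating form. These have exactly one extra syzygy when $g-2$ is a power of $2$, and none otherwise.
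\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we compute the syzygies of torsion line bundles on a general paracanonical curve of even genus. Let $C$ be a curve of genus $g=2p+2\ge4$ and $\eta$ a line bundle of order $\ell\ge3$. The paracanonical bundle $L:=\omega_C\otimes\eta$ has $g-1$ sections, and each power of $\eta$ defines a graded module
\[
	\Gamma_C(\eta^k,L):=\bigoplus_{n}H^0(C,\eta^k\otimes L^n)
\]
over $\Sym H^0(C,L)$. Chiodo, Eisenbud, Farkas and Schreyer (\cite{cefs}) studied these modules in order to construct divisors on the moduli space $\calR_{g,\ell}$ of pairs $(C,\eta)$. For $1\le k\le\ell-2$ the Hilbert function allows a pure resolution, and the resolution is pure exactly when the Koszul group $K_{p,1}(C;\eta^k,L)$ is zero. They were thus led to ask: \textbf{does this group vanish for a general pair $(C,\eta)$?}

They found that it does not always vanish. When $\ell=2k+1$ the module is self-dual, and when in addition $p$ is even, the dimension of the Koszul group is subject to a parity constraint. We call this the \emph{alternating case}. Their Torsion Bundle Conjecture (\cite[Conj.~B]{cefs}) says that parity is the only obstruction: \textbf{the group vanishes for a general pair, except in the alternating case with $\binom{2p-1}{p}$ odd, where it has dimension $1$.} The binomial coefficient is odd exactly when $p$ is a power of $2$, so the exceptional genera are $6,10,18,34,\dots$. We prove the conjecture for all genera and levels.

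\begin{theoremalpha}\label{Thm: A}
	Let $(C,\eta)$ be a general level $\ell$ curve of genus $g=2p+2\ge4$, and let $1\le k\le \ell-2$. Then
	\[
		\dim K_{p,1}(C;\eta^k,L)=
		\begin{cases}
			1&\text{if $\ell=2k+1$ and $p\in\{2,4,8,16,\dots\}$;}\\
			0&\text{otherwise.}
		\end{cases}
	\]
\end{theoremalpha}
The proof is completed in Theorem~\ref{Thm: Main}. Taking $k=\ell-2$, we see that the virtual divisors $\mathcal D_{g,\ell}\subset\calR_{g,\ell}$ whose classes are computed in \cite{cefs} are all genuine divisors. The theorem also determines every Betti number $b_{i,j}:=\dim K_{i,j}(C;\eta^k,L)$.

\begin{theoremalpha}\label{Thm: B}
	In the situation of Theorem~\ref{Thm: A}, we have
	\[
		b_{i,1}=b_{2p-1-i,2}=\frac{(2p+1)(p-i)}{p}\binom{2p}{i}\qquad\text{for }0\le i<p.
	\]
	In the exceptional cases $b_{p,1}=b_{p-1,2}=1$. All other Betti numbers are zero.
\end{theoremalpha}
This is deduced at the end of Section~\ref{Sect: Syzygies}.

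The proof has three steps. We first let $C$ degenerate to a rational nodal curve in such a way that $\eta$ becomes the direct image of a line bundle on the normalization. Many syzygies appear in the limit, and the residue theorem gives a bilinear form that obstructs their deformation. Next we move the nodes until this form becomes a perturbation of a Lefschetz operator on an exterior algebra. That suffices outside the alternating case. In the alternating case a kernel remains, namely the space of $\sltwo$-invariants in $(\bbC^2)^{\otimes(p-2)}$, and the next obstruction is a linear combination of $3$-cycles. The last step computes its kernel by an induction that passes from $n$ tensor factors to $2n+1$. This is where the powers of $2$ come from.

We now discuss earlier work. In \cite{cefs} the conjecture is verified by computer for $g\le16$ and small $\ell$, and the exceptions are explained by a symmetry of the Koszul differentials. We know of no published proof beyond that range. The same paper proves that the resolution is natural if $\eta^k$ is replaced by a general line bundle of degree $0$, and also that the resolution of $\Gamma_C(\eta,\omega_C)$ is natural. For the canonical bundle, the line bundles with extra syzygies had been identified with difference varieties by Farkas, Musta\c{t}\u{a} and Popa (\cite{fmp}).

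The case $k=0$ is the subject of the Prym--Green conjecture, which we do not address. It was proved in odd genus by Farkas and Kemeny (\cite{fk16}, \cite{fk18}). Payne and Willwacher (\cite{pw}) recently proved it in level $2$ for even $g$ between $20$ and $30$. They too argue that the syzygies of a special curve are obstructed.

Several of our tools are classical. Torsion-free limits of roots of line bundles were studied by Jarvis (\cite{jarvis}), and expansions of differentials in plumbing parameters can be found in Fay's book (\cite{fay}). The parity statement rests on a theorem of Mumford (\cite{mumford}). The difference of two $3$-cycles used in Section~\ref{Sect: Cycles} is known in physics as the scalar spin chirality (\cite{wwz}), and its action on a product of three irreducible representations was studied in \cite{levy}.

Section~\ref{Sect: Kernel} restates the problem in terms of vector bundles and proves the parity statement. The three steps above occupy Sections~\ref{Sect: Nodal}, \ref{Sect: Relations} and \ref{Sect: Cycles}, and they are combined in Section~\ref{Sect: Syzygies}.

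\section*{Conventions}
\begin{convention}
	The ground field is $\bbC$.
\end{convention}
\begin{convention}
	A \textbf{level $\ell$ curve} is a smooth connected projective curve with a line bundle of exact order $\ell$. The moduli space $\calR_{g,\ell}$ is irreducible.
\end{convention}
\begin{convention}
	Throughout, $g=2p+2\ge4$, $1\le k\le\ell-2$ and $k':=\ell-1-k$.
\end{convention}
\begin{convention}
	$\iota_\lambda$ is \textbf{contraction} with the linear functional $\lambda$. A linear map and its exterior powers are denoted by the same letter.
\end{convention}
\begin{convention}
	The \textbf{corank} of a bilinear form is the dimension of its left kernel.
\end{convention}

\section{Kernel Bundles on a Level Curve}\label{Sect: Kernel}
Let $(C,\eta)$ be a level $\ell$ curve. Since $H^0(\eta^k)=0$, the group $K_{p,1}(C;\eta^k,L)$ is the kernel of the Koszul differential
\begin{equation}\label{Eqn: Koszul}
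	\ext^pH^0(L)\otimes H^0(L\otimes\eta^k)\longrightarrow\ext^{p-1}H^0(L)\otimes H^0(L^2\otimes\eta^k).
\end{equation}
Its dimension is upper semi-continuous on $\calR_{g,\ell}$. We write $h_k$ for the minimum, which is the value at a general point.

For the rest of this section, $(C,\eta)$ is general. Then $L$ has no base points. Indeed, a base point would give $\eta\cong\calO_C(x-y)$, hence a map $C\to\bbP^1$ totally ramified at two points, and such curves have at most $2g-1<3g-3$ moduli. The kernel $M$ of $H^0(L)\otimes\calO_C\to L$ therefore has rank $2p$ and determinant $L^{-1}$.

Because $H^0(\eta^k)=H^1(L\otimes\eta^k)=0$, the groups $K_{i,j}$ vanish for $j\ne1,2$, and the standard description of Koszul cohomology (\cite{lazarsfeld}) reads
\begin{equation}\label{Eqn: KoszulBundle}
	K_{i,1}=H^0(\ext^iM\otimes L\otimes\eta^k),\qquad K_{i-1,2}=H^1(\ext^iM\otimes L\otimes\eta^k).
\end{equation}
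Riemann--Roch and Serre duality give
\begin{gather}
	\chi(\ext^iM\otimes L\otimes\eta^k)=\frac{(2p+1)(p-i)}{p}\binom{2p}{i},\label{Eqn: RR}\\
	h^1(\ext^iM\otimes L\otimes\eta^k)=h^0(\ext^{2p-i}M\otimes L\otimes\eta^{k'}).\label{Eqn: Serre}
\end{gather}
With $i=p$ these show that
\begin{equation}\label{Eqn: Dual}
	h_k=h_{k'}.
\end{equation}

The forced syzygy in the exceptional cases was found in \cite{cefs}. Here is a short derivation.

\begin{lemma}\label{Lemma: Parity}
	If $\ell=2k+1$ and $p$ is even, then $h_k\equiv\binom{2p-1}{p}\pmod 2$.
\end{lemma}
\begin{proof}
	Mumford's theorem (\cite{mumford}) states that $h^0\bmod 2$ is constant in a connected family of vector bundles with a non-degenerate $\omega_C$-valued quadratic form. For any bundle $M'$ of rank $2p$ and determinant $L^{-1}$, the wedge product is such a form on $\ext^pM'\otimes L\otimes\eta^k$. Degenerating $M$ to the associated graded of a full flag of subbundles, we may replace it by a sum of line bundles $M_1\oplus\dots\oplus M_{2p}$.

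	Then $\ext^pM\otimes L\otimes\eta^k$ is a sum of line bundles $N_S$ indexed by the $p$-element subsets $S\subset\{1,\dots,2p\}$, and complementary subsets give Serre dual bundles. Hence
	\[
		h_k\equiv\sum_{1\notin S}\chi(N_S)=\binom{2p-1}{p}(g-1)+\binom{2p-2}{p-1}\sum_{i\ge2}\deg M_i\pmod 2.
	\]
	Here $g-1$ is odd and $\binom{2p-2}{p-1}$ is even.
\end{proof}

By \eqref{Eqn: Dual} we may assume that $k\le k'$, that is, $2k+1\le\ell$. We do so in Sections~\ref{Sect: Nodal} and \ref{Sect: Relations}.

\section{Level Curves near a Rational Nodal Curve}\label{Sect: Nodal}
Here we bound $h_k$ by the corank of an explicit bilinear form. Fix distinct complex numbers $x_1,\dots,x_g,y_1,\dots,y_g$ such that
\[
	W:=\Bigl\{c\in\bbC^g:\ \sum c_j=\sum x_jc_j=\sum y_jc_j=\sum x_jy_jc_j=0\Bigr\}
\]
has dimension $g-4=2p-2$. Write $e_j$ for the $j$-th coordinate function on $\bbC^g$, and set $V:=\{c:\sum c_j=0\}$ and $V_j:=V\cap\ker e_j$. Let $q(z)$ be the diagonal matrix with entries $q_j(z):=(z-x_j)(z-y_j)$. Both $q(x_j)$ and $q(y_j)$ map $W$ into $V_j$, which has dimension $2p$. So
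\begin{equation}\label{Eqn: Tj}
	T_j(A,B):=q(x_j)A\wedge q(y_j)B\in\ext^{2p}V_j\cong\bbC
\end{equation}
is a bilinear form on $\ext^pW$, well defined up to a non-zero scalar. For any bilinear form $T$, put
\[
	T^\natural(A,B):=
	\begin{cases}
		T(A,B)&\text{if }2k+1<\ell;\\
		T(A,B)-(-1)^pT(B,A)&\text{if }2k+1=\ell.
	\end{cases}
\]

\begin{proposition}\label{Prop: Bound}
	Every linear combination $T$ of $T_1,\dots,T_g$ satisfies $h_k\le\corank T^\natural$.
\end{proposition}

We need two lemmas. The first identifies the space that will contain the limits of syzygies. Let $\varphi_0:=\sum_je_j\,dz/(z-x_j)$, a $V^*$-valued differential on $\bbP^1$. For $A\in\ext^pW$, set
\begin{equation}\label{Eqn: GA}
	G_A:=q(z)A\,\frac{dz}{\prod_j(z-x_j)}.
\end{equation}

\begin{lemma}\label{Lemma: Line}
	The map $A\mapsto G_A$ is an isomorphism from $\ext^pW$ onto the space of all $F\in\ext^pV\otimes H^0(\omega_{\bbP^1}(\sum x_j))$ such that $\iota_{\varphi_0}F=0$ and $\iota_{e_j}F(y_j)=0$ for every $j$.
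\end{lemma}
\begin{proof}
	The map $\varphi_0\colon V\otimes\calO\to\omega_{\bbP^1}(\sum x_j)\cong\calO(2p)$ is the evaluation map of the complete linear series, and $e_j$ is evaluation at $x_j$. In particular $e_j$ and $\varphi_0(y_j)$ are independent in $V^*$. Let $M'\subset\ker\varphi_0$ be the subsheaf of sections $w$ with $e_j(w(y_j))=0$ for all $j$. Computing in a local basis at $y_j$, we see that the space in the statement is $H^0((\ext^pM')(2p))$.

	A section of $M'(d)$ is a vector of polynomials of degree at most $d$ whose $j$-th entry vanishes at $x_j$ and at $y_j$. Hence $H^0(M'(1))=0$. A section of $M'(2)$ has the form $q(z)c$, and the conditions on $c$ are $\sum c_jq_j(z)=0$ and $\sum c_j(z-y_j)=0$. These say that $c\in W$. Thus $M'$ is the direct sum of $W\otimes\calO(-2)$ and line bundles of degree at most $-3$, and the lemma follows.
\end{proof}

We now construct the degeneration. Let $\Pi:=\prod_j(z-x_j)/(z-y_j)$. We use $u=\Pi$ as local coordinate at each $x_j$, and $v=1/\Pi$ at each $y_j$. Fix $\mu_1,\dots,\mu_g\in\bbC^*$, let $\tau$ be the coordinate on a small disc $\Delta$, and put $\tau_j:=\mu_j\tau$. Form a family of curves $C_\tau$ from $\bbP^1\times\Delta$ by replacing small discs about $x_j$ and $y_j$ with the neck $uv=\tau_j^\ell$.

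For $\tau\ne0$ the curve $C_\tau$ is smooth of genus $g$, and it is obtained from an open subset of $\bbP^1$ by identifying $g$ pairs of annuli. Let $\eta_\tau$ be the line bundle whose sections are the functions $f$ on this open subset with $f(v)=\tau_jf(u)$ on the $j$-th pair. The function $1/\Pi$ trivializes $\eta_\tau^\ell$. If $f$ trivializes $\eta_\tau^m$, then $f^\ell\Pi^m$ is constant, and taking winding numbers about $x_1$ gives $\ell\mid m$. So $(C_\tau,\eta_\tau)$ is a level $\ell$ curve.

\begin{lemma}\label{Lemma: Limit}
	Let $1\le m\le\ell-1$. The spaces $H^0(\omega_{C_\tau}\otimes\eta_\tau^m)$ are the fibers over $\tau\neq0$ of a vector bundle on $\Delta$ whose fiber at $0$ is $H^0(\omega_{\bbP^1}(\sum x_j))$. Outside the discs, a section $F$ of this bundle is a differential depending holomorphically on $\tau$. Its Laurent expansions $\sum_nF_nu^n\,du/u$ about $x_j$ and $\sum_nF'_nv^n\,dv/v$ about $y_j$ satisfy
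	\begin{equation}\label{Eqn: Glue}
		F'_{-n}=-\tau_j^{\,m+\ell n}F_n\qquad\text{for all }n\in\mathbb Z.
	\end{equation}
\end{lemma}
\begin{proof}
	Extend $\omega_{C_\tau}\otimes\eta_\tau^m$ over $\tau=0$ as follows. Away from the necks take the sheaf of relative differentials. On the $j$-th neck take the module $(u,\tau^{\ell-m})\,du/u^2$. Glue by the identity on the side of $x_j$ and by multiplication by $\tau_j^m$ on the side of $y_j$. The resulting coherent sheaf is flat over $\Delta$.

	On the neck it has generators $s_1=du/u$ and $s_2=\tau_j^{\ell-m}du/u^2$, with relations $vs_1=\tau_j^ms_2$ and $us_2=\tau_j^{\ell-m}s_1$. On the side of $y_j$ the generator $s_2$ is glued to $-dv$. The restriction of the sheaf to $C_0$ is therefore the direct image of $\omega_{\bbP^1}(\sum x_j)$. This has no $H^1$, so Grauert's base change theorem gives the vector bundle. Equation~\eqref{Eqn: Glue} is the gluing rule with $u=\tau_j^\ell/v$ substituted.
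\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: Bound}]
	\emph{The evaluation form.} Apply Lemma~\ref{Lemma: Limit} with $m=1$. Taking residues about the points $x_j$ identifies $H^0(\omega_{C_\tau}\otimes\eta_\tau)$ with
	\[
		V_\tau:=\Bigl\{c\in\bbC^g:\ \sum(1-\tau_j)c_j=0\Bigr\}
	\]
	for small $\tau$. Indeed, the residues lie in $V_\tau$ by \eqref{Eqn: Glue} and the residue theorem, and the map is bijective at $\tau=0$. Let $\varphi$ be the tautological $V_\tau^*$-valued differential. By \eqref{Eqn: Glue}, its polar coefficients of order at least $2$ are divisible by $\tau^{\ell-1}$ at $x_j$ and by $\tau^{\ell+1}$ at $y_j$. Since $\ell-1\ge k+1$,
	\begin{equation}\label{Eqn: Phi}
		\varphi\equiv\sum_je_j\Bigl(\frac{dz}{z-x_j}-\tau_j\frac{dz}{z-y_j}\Bigr)\pmod{\tau^{k+1}}.
	\end{equation}

	\emph{Limits of syzygies.} The kernel of \eqref{Eqn: Koszul} for $C_\tau$ consists of the elements $F\in\ext^pV_\tau\otimes H^0(\omega_{C_\tau}\otimes\eta_\tau^{k+1})$ with $\iota_\varphi F=0$. This equation can be tested at $4g-3$ fixed points outside the discs, so it is given by a matrix that is holomorphic on $\Delta$. The kernels for small $\tau\ne0$ therefore extend to a subbundle $\mathcal K$ near $0$, of rank at least $h_k$.

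	Let $F$ be a section of $\mathcal K$. Fix $j$, write $e=e_j$, and use the Laurent coefficients of Lemma~\ref{Lemma: Limit}. Modulo $\tau^{k+2}$, the expansions about $y_j$ begin
	\[
		\varphi\equiv\bigl(-\tau_je\,v^{-1}+\varphi_1'+\cdots\bigr)dv,\qquad
		F\equiv\bigl(-\tau_j^{k+1}F_0\,v^{-1}+F_1'+\cdots\bigr)dv.
	\]
	The coefficient of $v^{-1}$ in $\iota_\varphi F$ is zero. Dividing it by $\tau_j$, we get
	\begin{equation}\label{Eqn: Node}
		\iota_eF_1'\equiv-\tau_j^k\,\iota_{\varphi_1'}F_0\pmod{\tau^{k+1}}.
	\end{equation}
	By Lemma~\ref{Lemma: Line}, $F|_{\tau=0}=G_A$ for a unique $A\in\ext^pW$. The elements $A$ obtained in this way form a space of dimension at least $h_k$.

	\emph{Test differentials.} Let $W_\tau\subset\bbC^g$ be defined by the polynomial identities
	\[
		\sum(1-\tau_j)c_jq_j(z)=0,\qquad\sum c_j\bigl((z-y_j)-\tau_j(z-x_j)\bigr)=0.
	\]
	The two leading coefficients agree, so these are four linear equations, and at $\tau=0$ they define $W$. Hence the $W_\tau$ form a vector bundle near $0$. Given $B\in\ext^pW$, extend it to a section of $\ext^pW_\tau$ and define $G$ from it by formula \eqref{Eqn: GA}. Then $G$ takes values in $\ext^pV_\tau$, and its only poles are simple poles at the $x_j$. Moreover $\iota_{e_j}G(y_j)=0$, and $\iota_\varphi G\equiv0\bmod\tau^{k+1}$ by \eqref{Eqn: Phi}.

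	\emph{The residue computation.} From now on we work over $\bbC[\tau]/(\tau^{k+1})$, where $\varphi$, $F$ and $G$ are rational differentials on $\bbP^1$. By \eqref{Eqn: Glue}, $F$ is regular at $y_j$ and has at most a double pole at $x_j$, with $F_{-1}=-\tau_j^{k'}F_1'$. Let $\mathrm{vol}$ generate $\ext^{2p+1}V_\tau$. Away from the points $x_j,y_j$ the form $\varphi$ is nowhere zero, and $\iota_\varphi(F\wedge G)=0$. Thus
	\[
		F\wedge G=\theta\cdot\iota_\varphi\mathrm{vol}
	\]
	for a scalar rational differential $\theta$ that is regular away from these points.

	At $\tau=0$, the vectors $F_0$ and $G_1'$ are fixed non-zero multiples of $q(x_j)A$ and $q(y_j)B$. We may therefore normalize $T_j$ so that, at $\tau=0$,
	\[
		F_0\wedge G_1'=T_j(A,B)\,\iota_e\mathrm{vol},\qquad G_0\wedge F_1'=T_j(B,A)\,\iota_e\mathrm{vol}.
	\]
	Any quantity multiplied by $\tau^k$ or $\tau^{k'}$ may be evaluated at $\tau=0$.

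	At $x_j$ we have $\Pi=u$ and $\varphi=(e+O(u))\,du/u$. So $\Pi\theta$ has at most a simple pole, and its residue $r_j$ satisfies $r_j\,\iota_e\mathrm{vol}=-\tau_j^{k'}F_1'\wedge G_0$. Hence
	\[
		r_j=-(-1)^p\tau_j^{k'}T_j(B,A).
	\]
	At $y_j$ we use the identity $\iota_e(F\wedge G)=\theta\cdot\iota_e\iota_\varphi\mathrm{vol}$. The polar part of $\varphi$ is a multiple of $e$, so $\iota_e\iota_\varphi\mathrm{vol}$ is regular at $y_j$, and its value there is non-zero modulo $\tau$. Therefore $\theta$ is regular at $y_j$. Since $\Pi=1/v$, the residue $r_j'$ of $\Pi\theta$ satisfies
	\[
		r_j'\,\iota_e\iota_{\varphi_1'}\mathrm{vol}=\iota_eF_1'\wedge G_1'=-\tau_j^k\,\iota_{\varphi_1'}(F_0\wedge G_1')=\tau_j^kT_j(A,B)\,\iota_e\iota_{\varphi_1'}\mathrm{vol}.
	\]
	Here we used \eqref{Eqn: Node} and the fact that $\iota_{\varphi_1'}G_1'=0$ at $\tau=0$. Hence $r_j'=\tau_j^kT_j(A,B)$.

	The residues of $\Pi\theta$ add up to zero. The coefficient of $\tau^k$ in this relation is $\bigl(\sum_j\mu_j^kT_j\bigr)^\natural(A,B)=0$. As $B$ was arbitrary, the proposition holds for $T=\sum\mu_j^kT_j$. Such combinations are dense, and the corank can only increase in a limit.
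\end{proof}

When $p=1$ we have $W=0$, so $h_k=0$. In the next section we assume $p\ge2$ and write $s:=p-2$.

\section{Limits of Linear Relations}\label{Sect: Relations}
The forms $T_j$ simplify when the nodes are moved to a special position. To take these limits, we encode each form by a linear subspace.

Let $W$ be any vector space of dimension $2p-2$, and $R\subset W\oplus W$ a subspace of dimension $2p-4$. The two summands map to the quotient by $R$, say by $\pi_1$ and $\pi_2$. We set
\[
	T_R(A,B):=\pi_1A\wedge\pi_2B\in\ext^{2p}\bigl((W\oplus W)/R\bigr)\cong\bbC\qquad(A,B\in\ext^pW).
\]
Suppose that $R=\{(c,\rho c):\lambda(c)=\lambda'(c)=0\}$ for an automorphism $\rho$ and independent functionals $\lambda,\lambda'$. The map $(c,c')\mapsto(\lambda(c),\lambda'(c),\rho c-c')$ identifies the quotient with $\bbC^2\oplus W$. So, up to a non-zero scalar,
\begin{equation}\label{Eqn: Spinor}
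	T_R(A,B)=\rho(\iota_\lambda\iota_{\lambda'}A)\wedge B.
\end{equation}

\begin{definition}
	A finite family of subspaces $R_i\subset W\oplus W$ is \textbf{admissible} if two conditions hold. First, $\dim R_i\ge2p-4$ for all $i$. Second, if equality holds for all $i$, then $h_k\le\corank T^\natural$ for every linear combination $T$ of the forms $T_{R_i}$.
\end{definition}

In the situation of Section~\ref{Sect: Nodal}, the subspace
\begin{equation}\label{Eqn: Geometric}
	R_i=\Bigl\{(c,c')\in W\oplus W:\ c_j'=\frac{q_j(x_i)}{q_j(y_i)}\,c_j\text{ for all }j\ne i\Bigr\}
\end{equation}
is the kernel of the map $(c,c')\mapsto q(x_i)c-q(y_i)c'$ to $V_i$. Its dimension is at least $2p-4$, and in case of equality $T_{R_i}$ is proportional to $T_i$. By Proposition~\ref{Prop: Bound}, any family of these subspaces is admissible.

Admissibility is preserved by isomorphisms of $W$. It is also preserved if we rescale the second component of an $R_i$, since this only rescales $T_{R_i}$. Finally, it is preserved by \textbf{limits}, in the following sense. Let $W_t$ be the fibers of a vector bundle, let $(R_{i,t})_i$ be admissible along a sequence $t\to0$, and suppose that $R_{i,0}\subset W_0\oplus W_0$ contains all limits of vectors of $R_{i,t}$. Then $(R_{i,0})_i$ is admissible. Indeed, $\dim R_{i,0}\ge2p-4$. In case of equality, $R_{i,t}$ eventually has this dimension and converges to $R_{i,0}$, so the suitably scaled forms converge too.

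Our first limit splits $W$ into two halves.

\begin{lemma}\label{Lemma: Split}
	Let $I$ and $J$ be disjoint sets with $p+2$ and $p$ elements. Let $(a_j,b_j)\in\bbC^2$ for $j\in I\cup J$, and assume that the points indexed by $I$ are not collinear. Let $I'\subset I$ be such that $b_i\ne b_j$ whenever $i\in I'$ and $j\ne i$. Set
	\[
		W:=\Bigl\{c\in\bbC^I:\sum c_j=\sum a_jc_j=\sum b_jc_j=0\Bigr\}\oplus\Bigl\{c\in\bbC^J:\sum c_j=0\Bigr\}
	\]
	and $\rho_{ij}:=(a_i-a_j)/(b_i-b_j)$. Then the subspaces
	\[
		R_i:=\{(c,c')\in W\oplus W:\ c_j'=\rho_{ij}c_j\text{ for all }j\ne i\}\qquad(i\in I')
	\]
	form an admissible family.
\end{lemma}
\begin{proof}
	Since limits are allowed, we may assume that the points $(a_j,b_j)$ are general. In Section~\ref{Sect: Nodal}, take
	\[
		(x_j,y_j)=\Bigl(ta_j,\frac1{tb_j}\Bigr)\ \text{ for }j\in I,\qquad(x_j,y_j)=\Bigl(\frac1{tb_j},ta_j\Bigr)\ \text{ for }j\in J.
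	\]
	Write the coordinates used there as $b_jc_j$ for $j\in I$ and as $tb_jc_j$ for $j\in J$. The four equations of that section become
	\begin{gather*}
		\sum_Ib_jc_j+t\sum_Jb_jc_j=0,\qquad t\sum_Ia_jb_jc_j+\sum_Jc_j=0,\\
		\sum_Ic_j+t^3\sum_Ja_jb_jc_j=0,\qquad\sum_Ia_jc_j+t\sum_Ja_jc_j=0.
	\end{gather*}
	At $t=0$ they are independent and define the stated space. For $i\in I$,
	\[
		\frac{q_j(x_i)}{q_j(y_i)}=t^2b_i^2\,\rho_{ij}\,\frac{1-t^2a_ib_j}{1-t^2a_jb_i}.
	\]
	Remove the factor $t^2b_i^2$ from \eqref{Eqn: Geometric} by rescaling, and let $t\to0$.
\end{proof}

In the second limit, all but one of the points of $I$ lie on two lines, and the lines come together.

\begin{lemma}\label{Lemma: Model}
	Let $z_0,\dots,z_s,\delta_1,\dots,\delta_s$ be general complex numbers, and put
	\[
		r_{am}:=\frac{z_a-z_m+\delta_m}{z_a-z_m-\delta_m}\qquad(0\le a\le s,\ 1\le m\le s).
	\]
	Let $W=\bbC^{2s+2}$ have coordinates $\alpha_1,\dots,\alpha_s,\beta_1,\dots,\beta_s,\gamma,\sigma$. Let $\rho_a$ be the automorphism that multiplies $\alpha_m$ by $r_{am}$, multiplies $\sigma$ by $-1$, and fixes the other coordinates. Then the subspaces
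	\begin{align*}
		R_0&:=\{(c,\rho_0c):\ \sigma(c)=\gamma(c)=0\},\\
		R_a&:=\Bigl\{(c,\rho_ac):\ \beta_a(c)=\sum_m(r_{am}-1)\alpha_m(c)=0\Bigr\}\qquad(1\le a\le s)
	\end{align*}
	have dimension $2p-4$ and form an admissible family.
\end{lemma}
\begin{proof}
	The dimensions are as stated because $r_{aa}=-1$. After a translation we may assume $z_0=0$. We apply Lemma~\ref{Lemma: Split} to points depending on a parameter $t$, and compute the limit as $t\to0$ on each summand. Primes denote the second component.

	\emph{The first summand.} Let $I=\{0\}\sqcup I_1\sqcup I_2\sqcup\{\infty\}$ with $|I_1|=\lfloor p/2\rfloor$ and $|I_2|=\lceil p/2\rceil$. Choose $|I_2|-1$ elements of $I_1$ and $|I_1|-1$ elements of $I_2$, label them $1,\dots,s$, and put $I':=\{0,1,\dots,s\}$. Choose general numbers $z_j$ for the two remaining elements of $I_1\cup I_2$. Take
	\[
		(a_j,b_j)=
		\begin{cases}
			(0,0)&\text{if }j=0;\\
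			(z_j,z_j)&\text{if }j\in I_1;\\
			((1+t)z_j,z_j)&\text{if }j\in I_2;\\
			(-1/t,1/t)&\text{if }j=\infty.
		\end{cases}
	\]
	Put $d_j:=z_jc_j$ for $j\in I_1\cup I_2$, and $S_n:=\sum_{j\in I_n}d_j$. The three equations determine $c_0$ and say that $c_\infty=t^2S_2/2$ and $S_1=-(1+t/2)S_2$. With $\sigma:=S_2/t^2$, the first summand becomes
	\[
		\{(d,\sigma):\ S_2=t^2\sigma,\ S_1=-(1+t/2)t^2\sigma\}.
	\]
	These spaces form a vector bundle near $t=0$, with special fiber $\Psi\oplus\bbC$, where $\Psi:=\{d:S_1=S_2=0\}$.

	For $1\le a\le s$, let $\beta_a(d):=\sum_jd_j/(z_a-z_j)$, where $j$ runs over whichever of $I_1,I_2$ does not contain $a$. These functionals are coordinates on $\Psi$. Indeed, if $S_n=0$, then the numerator of $\sum_{j\in I_n}d_j/(z-z_j)$ has degree at most $|I_n|-2$, so it cannot have $|I_n|-1$ zeros unless it vanishes.

	Consider the subspace indexed by $a\ge1$. We have $\rho_{aj}\to1$ for $j\in I_1\cup I_2$ with $j\ne a$, and $\rho_{a\infty}\to-1$. So in the limit $\sigma'=-\sigma$ and $d_j'=d_j$ for $j\ne a$. As $d,d'\in\Psi$, this gives $d'=d$. Summing the equations $d_j'=\rho_{aj}d_j$ over the set not containing $a$ gives
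	\begin{align*}
		S_2'&=(1+t)S_2-tz_a\beta_a(d)&&\text{if }a\in I_1,\\
		S_1'&=S_1+tz_a\beta_a(d)&&\text{if }a\in I_2.
	\end{align*}
	The $S_n$ and $S_n'$ are $O(t^2)$, so $\beta_a(d)=0$ in the limit.

	For the subspace indexed by $0$, the multipliers $\rho_{0j}$ on $I_1$, $I_2$ and $\infty$ are $1$, $1+t$ and $-1$. Hence $\sigma'=(1+t)\sigma=-\sigma$, which forces $\sigma=\sigma'=0$. In the limit $d'=d$.

	\emph{The second summand.} For $J$ take the $s$ points $(z_m-\delta_m,z_m+\delta_m)$ together with $(2t^2,t^2)$ and $(t^2,t^2)$. Call the first $s+1$ coordinates of $\bbC^J$ by the names $\alpha_1,\dots,\alpha_s,\gamma/t$, and eliminate the last one. If $*$ denotes the last point, the subspace indexed by $i$ is given by $c_j'=\rho_{ij}c_j$ and $\sum_{j\in J}(\rho_{ij}-\rho_{i*})c_j=0$. The multiplier of $\alpha_m$ tends to $r_{im}$.

	For $i=a\ge1$, the last two multipliers tend to $1$ and differ by $O(t^2)$. In the limit we get $\gamma'=\gamma$ and $\sum_m(r_{am}-1)\alpha_m=0$. For $i=0$, the last two multipliers are $2$ and $1$. Then $\gamma=O(t)$, so in the limit $\gamma=\gamma'=0$.

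	Thus all limit vectors lie in the stated subspaces, which are therefore admissible.
\end{proof}

We now express the resulting bound in terms of operators. Let $E=\bigoplus E^i$ be the exterior algebra of the space with coordinates $\alpha_m,\beta_m$. Let $\varepsilon_m$ be the diagonal operator on $E$ that is $+1$ on monomials containing the basis vector dual to $\alpha_m$, and $-1$ on the others. For $0\le a\le s$ and $m\ne a$, put $x_{am}:=\delta_m/(z_a-z_m)$. Define multilinear polynomials in the $\varepsilon_m$ by
\[
	\Phi_0:=\prod_m(1+x_{0m}\varepsilon_m),\qquad\Phi_a:=\varepsilon_a\prod_{m\ne a}(1+x_{am}\varepsilon_m)\quad(1\le a\le s),
\]
and set
\begin{equation}\label{Eqn: Omega}
	\Omega(\delta):=\sum_{a,m=1}^s\iota_{\beta_a}\iota_{\alpha_m}\frac{\partial\Phi_a}{\partial\varepsilon_m}.
\end{equation}
Let $\Omega^+(\delta)$ be obtained from \eqref{Eqn: Omega} by keeping only the terms of even degree in the $\varepsilon$'s. At $\delta=0$ both operators equal $Y:=\sum_a\iota_{\beta_a}\iota_{\alpha_a}$. Finally, for operators $\Omega$ of degree $-2$ and $N$ of degree $0$ on $E$, put
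\[
	\kappa(\Omega,N):=2\dim\ker(\Omega|_{E^{s+1}})+\dim\{(v,w)\in E^s\oplus E^{s+2}:\Omega v=0,\ \Omega w=Nv\}.
\]
This number is upper semi-continuous, and it does not change when $N$ is multiplied by a non-zero scalar.

\begin{proposition}\label{Prop: Operator}
	If $2k+1<\ell$, then $h_k\le\kappa(Y,\mathrm{id})$. If $2k+1=\ell$, then
	\[
		h_k\le\kappa\Bigl(\Omega^+(\delta),\sum_m\delta_m\varepsilon_m\Bigr)
	\]
	for all $\delta$ and all distinct $z_1,\dots,z_s$.
\end{proposition}
\begin{proof}
	Take $W$ as in Lemma~\ref{Lemma: Model}, and define $\varepsilon_\sigma$ from $\sigma$ as $\varepsilon_m$ was defined from $\alpha_m$. We have $r_{am}=(1+x_{am})/(1-x_{am})$ for $m\ne a$, so $\rho_a$ acts on $\ext W$ as a non-zero multiple of $\varepsilon_\sigma\Phi_a$. Also $(r_{am}-1)\Phi_a\iota_{\alpha_m}=2\iota_{\alpha_m}\partial\Phi_a/\partial\varepsilon_m$. By \eqref{Eqn: Spinor}, a suitable linear combination of $T_{R_0},\dots,T_{R_s}$ is
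	\[
		T(A,B)=\Theta A\wedge B,\qquad\Theta:=\varepsilon_\sigma\Omega(\delta)+\iota_\sigma\iota_\gamma\Phi_0.
	\]
	Decompose $\ext^pW=E^{s+2}\oplus E^{s+1}\oplus E^{s+1}\oplus E^s$ according to the basis vectors dual to $\gamma$ and $\sigma$. This shows that the kernel on $\ext^pW$ of any operator $\varepsilon_\sigma\Omega+\iota_\sigma\iota_\gamma N$ has dimension $\kappa(\Omega,N)$. Letting $\delta\to0$ gives the first claim.

	For the second claim, define adjoints by $\Theta A\wedge B=A\wedge\Theta^*B$. Then $T^\natural(A,B)=(\Theta-\Theta^*)A\wedge B$. A product of two contractions is self-adjoint, while each $\varepsilon$ is anti-self-adjoint. In each term of $\Theta$ the $\varepsilon$'s commute with the two contractions. Hence
	\[
		\tfrac12(\Theta-\Theta^*)=\varepsilon_\sigma\Omega^+(\delta)+\iota_\sigma\iota_\gamma\Phi_0^-,
	\]
	where $\Phi_0^-$ is the odd part of $\Phi_0$. It remains to observe that $z_0\Phi_0^-\to\sum\delta_m\varepsilon_m$ as $z_0\to\infty$, and to use semi-continuity.
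\end{proof}

\section{Three-Cycles on a Tensor Power}\label{Sect: Cycles}
This section is independent of the previous ones. Let $U=\bbC^2$ be the standard representation of $\sltwo=\langle X,Y,H\rangle$, where $[X,Y]=H$. On $U^{\otimes n}$, the transposition of the factors $a$ and $b$ is
\begin{equation}\label{Eqn: Transposition}
	P_{ab}=\tfrac12+X_aY_b+Y_aX_b+\tfrac12H_aH_b.
\end{equation}
For distinct $a,b,c$ set $\chi_{abc}:=[P_{ab},P_{bc}]$. This is the difference of the two $3$-cycles on $\{a,b,c\}$. It is alternating in its indices, commutes with $\sltwo$, annihilates $\Sym^nU$, and is a real skew-symmetric matrix in the standard basis. Given distinct $z_1,\dots,z_n$ and arbitrary $\delta_1,\dots,\delta_n$, define
\begin{equation}\label{Eqn: Q}
	Q:=\sum_{a,b,c\text{ distinct}}\frac{\delta_b^2\,\delta_c}{(z_a-z_b)(z_a-z_c)}\,\chi_{abc}.
\end{equation}

\begin{proposition}\label{Prop: Cycles}
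	Let $n\ge1$, and let $z$ and $\delta$ be general.
	\begin{enumerate}
		\item If $n+1$ is a power of $2$, then $\ker Q=\Sym^nU$.
		\item The space of $\sltwo$-invariants in $\ker Q$ has dimension at most $1$, and it is zero unless $n+2$ is a power of $2$.
	\end{enumerate}
\end{proposition}

The induction step rests on the following computation.

\begin{lemma}\label{Lemma: Merge}
	Index the factors of $U^{\otimes(2m+1)}$ by $\{0\}\sqcup A\sqcup B$ with $|A|=|B|=m\ge1$. The operator $\chi:=\sum_{b\in A,\,c\in B}\chi_{0bc}$ preserves $U\otimes\Sym^mU\otimes\Sym^mU$, and its kernel on that space is $\Sym^{2m+1}U$.
\end{lemma}
\begin{proof}
	Put $P_{0A}:=\sum_{b\in A}P_{0b}$, and define $P_{0B}$ and $P_{AB}$ in the same way. These operators preserve the subspace, and $\chi=[P_{0A},P_{AB}]$. Since $\Sym^mU\otimes\Sym^mU=\bigoplus_{i=0}^m\Sym^{2i}U$, the subspace contains $\Sym^{2m+1}U$ once and $\Sym^{2i+1}U$ twice for each $0\le i<m$. A skew-symmetric operator on a plane is zero or invertible. So it is enough to show that $\chi\ne0$ on each of the two-dimensional multiplicity spaces.

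	The $i$-th such space is the sum of two lines, coming from $\Sym^{2i}U$ and $\Sym^{2i+2}U$. By \eqref{Eqn: Transposition}, $P_{AB}$ is a non-constant affine function of the Casimir operator of $A\cup B$, so it has distinct eigenvalues on these lines. The involution exchanging $A$ and $B$ also preserves both lines. Suppose that $\chi=0$ on this space. Then $P_{0A}$ preserves both lines, so it commutes with the involution, and hence $P_{0A}=P_{0B}$ there. By \eqref{Eqn: Transposition} again, the only eigenvalues of $P_{0A}$ are $m$ and $-1$, while $P_{0A}+P_{0B}$ acts on the first line by $m+i$. This is impossible, because $-2<m+i<2m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop: Cycles}]
	By semi-continuity it is enough to bound the kernel for one choice of parameters, or for a limit of such choices. We use real parameters, so that all operators are skew-symmetric and diagonalizable.

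	For a set $A$ of indices, let $Q_A$ be the part of \eqref{Eqn: Q} with $a,b,c\in A$. If $A$ and $B$ are disjoint and we translate the points $z_b$ $(b\in B)$ to infinity, then
	\begin{equation}\label{Eqn: Separate}
		Q_{A\cup B}\longrightarrow Q_A+Q_B.
	\end{equation}
	The two summands act on different tensor factors, and scaling the $\delta_b$ $(b\in B)$ scales $Q_B$. For general parameters, therefore,
	\begin{equation}\label{Eqn: TensorKernel}
		\ker(Q_A+Q_B)=\ker Q_A\otimes\ker Q_B.
	\end{equation}

	We prove (1) by induction. The case $n=1$ is trivial. Assume the claim for $m$, let $n=2m+1$, and index the factors by $\{0\}\sqcup A\sqcup B$ with $|A|=|B|=m$. Choose general parameters on $A$ and $B$. Let $K\subset U^{\otimes2m}$ be the kernel of $Q_{A\cup B}$. By \eqref{Eqn: TensorKernel}, the limit operator in \eqref{Eqn: Separate} has kernel $K_\infty:=\Sym^mU\otimes\Sym^mU$.

	We claim that $K\to K_\infty$ as $B$ moves to infinity. The representation $K_\infty$ is multiplicity free. So on the space of highest weight vectors of any given weight, the limit operator has corank $0$ or $1$. The corank of a nearby skew-symmetric operator is no larger and has the same parity, so it is the same. Thus $\dim K=\dim K_\infty$ near the limit, which proves the claim.

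	Now take $\delta_0=0$. As $z_0\to\infty$,
	\[
		Q=Q_{A\cup B}+z_0^{-2}\bigl(Z+O(z_0^{-1})\bigr),\qquad Z:=\sum_{b\ne c\text{ in }A\cup B}\delta_b^2\delta_c\,\chi_{0bc}.
	\]
	Let $\pi$ be the orthogonal projection onto $U\otimes K$, so that $\pi Q_{A\cup B}=0$. Any limit $v$ of vectors in $\ker Q$ lies in $U\otimes K$ and satisfies $\pi Zv=0$. Hence the general corank of $Q$ is at most the corank of $\pi Z$ on $U\otimes K$. By the claim, the same bound holds with $K$ replaced by $K_\infty$, and we make this replacement.

	If $b$ and $c$ both lie in $A$, or both in $B$, then $\pi\chi_{0bc}\pi=0$. This is because $P_{bc}$ fixes $U\otimes K_\infty$ pointwise and anticommutes with $\chi_{0bc}$. For $b\in A$ and $c\in B$, the operator $\pi\chi_{0bc}\pi$ does not depend on $b$ and $c$. So on $U\otimes K_\infty$,
	\[
		\pi Z=\frac1{m^2}\Bigl(\sum_{b\in A}\delta_b^2\sum_{c\in B}\delta_c-\sum_{c\in B}\delta_c^2\sum_{b\in A}\delta_b\Bigr)\chi.
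	\]
	The scalar is non-zero for general $\delta$. By Lemma~\ref{Lemma: Merge}, the general corank of $Q$ is at most $\dim\Sym^nU$. Since $Q$ annihilates $\Sym^nU$, this proves (1).

	For (2), choose $m$ such that $m+1$ is a power of $2$ and $m\le n\le2m$. Split the indices into $A$ and $B$ with $|A|=m$. By (1), \eqref{Eqn: Separate} and \eqref{Eqn: TensorKernel}, the dimension in question is at most that of the invariants in $\Sym^mU\otimes U^{\otimes(n-m)}$. This is $0$ if $n<2m$ and $1$ if $n=2m$.
\end{proof}

\section{Syzygies of Torsion Bundles}\label{Sect: Syzygies}
We can now combine Propositions~\ref{Prop: Operator} and \ref{Prop: Cycles}.

\begin{theorem}\label{Thm: Main}
	We have $h_k=1$ if $\ell=2k+1$ and $p\ge2$ is a power of $2$. Otherwise $h_k=0$.
\end{theorem}
\begin{proof}
	By \eqref{Eqn: Dual} we may assume $2k+1\le\ell$. The case $p=1$ was settled in Section~\ref{Sect: Nodal}, so let $s=p-2\ge0$.

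	\emph{The Lefschetz structure.} The algebra $E$ is the tensor product of the exterior algebras of $s$ planes, the $a$-th with coordinates $\alpha_a,\beta_a$. Put $Y_a:=\iota_{\beta_a}\iota_{\alpha_a}$. Let $X_a$ be multiplication by the bivector of the $a$-th plane for which $Y_aX_a(1)=1$. Define $\varepsilon_a'$ from $\beta_a$ as $\varepsilon_a$ was defined from $\alpha_a$, and set
	\[
		H_a:=[X_a,Y_a]=\tfrac12(\varepsilon_a+\varepsilon_a'),\qquad D_a:=\tfrac12(\varepsilon_a-\varepsilon_a').
	\]
	We obtain $s$ commuting copies of $\sltwo$. The diagonal operators $D_a$ commute with them and have eigenvalues $0,\pm1$. The common kernel of the $D_a$ is the product of the even parts of the $s$ factors, which is the representation $U^{\otimes s}$.

	For the diagonal $\sltwo$, the lowering operator is $Y=\sum Y_a$ and $E^{s+i}$ is the space of weight $i$. Hence $Y$ is injective on $E^{s+1}$, $Y^2$ is injective on $E^{s+2}$, and
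	\begin{equation}\label{Eqn: Lefschetz}
		E^s=E^{\sltwo}\oplus Y(E^{s+2}),\qquad E^{\sltwo}=\ker(Y|_{E^s}).
	\end{equation}
	In particular $\kappa(Y,\mathrm{id})=0$. By Proposition~\ref{Prop: Operator}, $h_k=0$ when $2k+1<\ell$.

	\emph{The self-dual case.} Let $2k+1=\ell$, and fix general $z$ and $\delta$. Write $X_\delta:=\sum\delta_aX_a$, and similarly $H_\delta$ and $D_\delta$. Put $N:=\sum\delta_a\varepsilon_a=H_\delta+D_\delta$. The operator $\Omega_t:=\Omega^+(\sqrt t\,\delta)$ is a polynomial in $t$. We have $\Omega_t=Y+t\Omega'+O(t^2)$, where
	\[
		\Omega'=\sum_a\sum_{\substack{b<c\\ b,c\ne a}}x_{ab}x_{ac}\bigl(Y_a\varepsilon_b\varepsilon_c+\iota_{\beta_a}\iota_{\alpha_b}\varepsilon_a\varepsilon_c+\iota_{\beta_a}\iota_{\alpha_c}\varepsilon_a\varepsilon_b\bigr).
	\]
	For small $t$, the operator $\Omega_t$ is injective on $E^{s+1}$. By Proposition~\ref{Prop: Operator}, the solutions $(v,w)\in E^s\oplus E^{s+2}$ of
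	\begin{equation}\label{Eqn: System}
		\Omega_tv=0,\qquad\Omega_tw=Nv
	\end{equation}
	then form a space of dimension at least $h_k$ for small $t\ne0$. These spaces extend to a vector bundle near $t=0$. Let $(v+t\dot v+\cdots,\ w+t\dot w+\cdots)$ be a section of it.

	At $t=0$ we have $Yv=0$, so $v$ is invariant and $H_\delta v=[X_\delta,Y]v=-YX_\delta v$. The second equation becomes $Y(w+X_\delta v)=D_\delta v$. The right side is invariant, so both sides vanish by \eqref{Eqn: Lefschetz}. As $\delta$ is general, $\ker D_\delta=U^{\otimes s}$. Therefore
	\[
		v\in\mathcal I:=(U^{\otimes s})^{\sltwo},\qquad w=-X_\delta v.
	\]
	If $s$ is odd, then $\mathcal I=0$ and $h_k=0$.

	\emph{The alternating case.} Let $s$ be even. Write $\langle\cdot,\cdot\rangle$ for the wedge pairing on $E$, with values in $E^{2s}\cong\bbC$. The $X_a$ and $Y_a$ are self-adjoint, while $H_a$, $D_a$ and $N$ are anti-self-adjoint. Hence $\mathcal I$ is orthogonal to the other joint eigenspaces of the $D_a$ and to the non-trivial isotypic components of $U^{\otimes s}$. In particular, the pairing is non-degenerate on $\mathcal I$.

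	The terms of order $t$ in \eqref{Eqn: System} are $Y\dot v=-\Omega'v$ and $Y\dot w+\Omega'w=N\dot v$. Pair the second equation with $v'\in\mathcal I$. Using $Yv'=0$ and $Nv'=-YX_\delta v'$, we find
	\[
		-\langle\Omega'X_\delta v,v'\rangle=\langle N\dot v,v'\rangle=\langle Y\dot v,X_\delta v'\rangle=-\langle X_\delta\Omega'v,v'\rangle.
	\]
	Thus $[X_\delta,\Omega']v$ has no component in $\mathcal I$.

	We compute this component. The terms of $\Omega'$ containing $\iota_{\beta_a}\iota_{\alpha_m}$ with $m\ne a$ change the eigenvalue of $D_a$, so they do not contribute. On $U^{\otimes s}$ we have $\varepsilon_b=H_b$, and
	\[
		[X_\delta,Y_aH_bH_c]=\delta_aH_aH_bH_c-2\delta_bY_aX_bH_c-2\delta_cY_aH_bX_c.
	\]
	Since $v$ is invariant, we may replace this element of $\sltwo^{\otimes3}$ by its invariant part. The invariants in $\sltwo^{\otimes3}$ form the line $\ext^3\sltwo$, and the projection onto it is antisymmetrization. By \eqref{Eqn: Transposition}, this line is spanned by $\chi_{abc}$. So the invariant part is $(\delta_b-\delta_c)\chi_{abc}$ times a universal non-zero constant. Finally,
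	\[
		\sum_a\sum_{\substack{b<c\\ b,c\ne a}}x_{ab}x_{ac}(\delta_b-\delta_c)\chi_{abc}=Q
	\]
	is the operator \eqref{Eqn: Q} with $n=s$. Hence $Qv=0$.

	We conclude that $h_k\le\dim(\mathcal I\cap\ker Q)$. For $s=0$ this dimension is $1$. For $s>0$, Proposition~\ref{Prop: Cycles} shows that it is at most $1$, and that it is $0$ unless $p=s+2$ is a power of $2$. If $p\ge2$ is a power of $2$, then $\binom{2p-1}{p}$ is odd, so $h_k=1$ by Lemma~\ref{Lemma: Parity}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm: B}]
	Contraction with an element of $H^0(L)^*$ maps $K_{i+1,1}$ to $K_{i,1}$. By \eqref{Eqn: KoszulBundle}, a non-zero element of $K_{i+1,1}$ has a non-zero value in $\ext^{i+1}H^0(L)$ at some point of $C$, and the contractions of that value span a space of dimension at least $i+1$. So $b_{i+1,1}\ne0$ implies $b_{i,1}\ge i+1$. Since $b_{p,1}\le1$, we get $b_{i,1}=0$ for all $i>p$.

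	The same holds with $k'$ in place of $k$. By \eqref{Eqn: KoszulBundle} and \eqref{Eqn: Serre}, it follows that $b_{i-1,2}=0$ for all $i<p$. The remaining Betti numbers are now given by \eqref{Eqn: RR} and Theorem~\ref{Thm: Main}.
\end{proof}

\end{document}
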